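\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\DD{\mathbb{D}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\bv{1+\mathrm{bv}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}

\title[Unsmoothable actions on noncompact one--manifolds]{Unsmoothable mapping class group actions on noncompact one--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite index subgroup of the mapping class group of a surface of complexity at least five has no faithful $C^{\bv}$ action on the real line. For all such surfaces, this removes the compactness hypothesis from a theorem of Baik--Kim--Koberda. It answers their question about braid groups on seven or more strands. When the Euler characteristic is at most $-10$, we also exclude faithful $C^{1+\tau}$ actions for every $\tau>0$, which for braid groups is optimal in the H\"older scale. The proof produces a single nontrivial element that dies in every action on an interval with a global fixed point. It rests on a structure theorem for actions on the line of fundamental groups of quasi--projective surfaces.
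\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Consider an orientable surface $S$ with genus $g$, with $n$ marked points and with $b$ boundary circles. Its complexity and Euler characteristic are
\[c(S)=3g-3+n+b,\qquad \chi(S)=2-2g-n-b.\]
In this paper $M$ is a one--manifold with finitely many components. It may have boundary, and it need not be compact. Regularity is always local: a $C^1$ diffeomorphism is $C^{\bv}$, respectively $C^{1+\tau}$, if on each compact interval its derivative has bounded variation, respectively is $\tau$--H\"older. A group \emph{virtually embeds} into another if one of its finite index subgroups embeds. Our starting point is the following.

\begin{thm}[Baik--Kim--Koberda \cite{BKK}]\label{t:bkk}
Suppose $M$ is compact. Then $\Mod(S)$ virtually embeds into $\Diff_+^{\bv}(M)$ exactly when $c(S)\le1$.
\end{thm}

The obstruction behind Theorem \ref{t:bkk} is a right-angled Artin subgroup. It says nothing about the line, on which all right-angled Artin groups act faithfully by $C^\infty$ diffeomorphisms \cite{BKK2}. We show that compactness can nevertheless be dropped.

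\begin{thm}\label{t:main}
Let $M$ be compact or not.
\begin{enumerate}
\item If $c(S)\ge5$, then $\Mod(S)$ does not virtually embed into $\Diff_+^{\bv}(M)$.
\item If $\chi(S)\le-10$, then $\Mod(S)$ does not virtually embed into $\Diff_+^{1+\tau}(M)$ for any $\tau>0$.
\end{enumerate}
\end{thm}

It is asked in \cite[Question 2]{BKK} whether the braid group $B_n$, for $n\ge4$, virtually embeds into $\Diff^\infty_+(\R)$. The answer is negative for $n\ge7$:

\begin{cor}\label{c:braid}
The group $B_n$ does not virtually embed into $\Diff_+^{\bv}(\R)$ if $n\ge7$, nor into any $\Diff_+^{1+\tau}(\R)$ with $\tau>0$ if $n\ge11$.
\end{cor}

One cannot take $\tau=0$, because pure braid groups are residually torsion--free nilpotent and so embed into $\Diff^1_+(\R)$ \cite{FF}.

Write $\Gamma_n$ for the pure mapping class group of the sphere with $n$ marked points. Most of our work goes into the next statement, in which the element does not depend on the action.

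\begin{thm}\label{t:kernel}
Let $(n,r)$ be $(5,\bv)$, or $(7,1+\tau)$ with $\tau>0$. Every finite index subgroup $G<\Gamma_n$ contains a nontrivial element which acts trivially in each orientation--preserving $C^r$ action of $G$ on an interval with a global fixed point. The interval may be open, closed or half--open.
\end{thm}

This gives the full range of complexities when $M$ is, for instance, a half--line.

\begin{cor}\label{c:half}
Theorem \ref{t:bkk} holds whenever no component of $M$ is homeomorphic to $\R$.
\end{cor}

The proof of Theorem \ref{t:kernel} has two parts. One is a form of Kopell's Lemma, which controls an action away from its minimal set. The other describes the action on the minimal set, and uses no differentiability. We write $\DD$ for the unit disk. A \emph{meridian} is an element conjugate to a nonzero power of a small loop around a component of the divisor $D$ below. Radon measures are understood to be nonzero.

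\begin{thm}\label{t:disk}
Let $\overline X_0$ be a smooth complex projective surface, and let $D$ be a simple normal crossing divisor whose local fundamental groups inject into $\pi_1(\overline X_0\setminus D)$. Let $X$ be a connected finite cover of $\overline X_0\setminus D$. Suppose that $G=\pi_1(X)$ acts minimally on $\R$ by increasing homeomorphisms, that it preserves no Radon measure, and that every meridian in $G$ has a fixed point. Then there exist
\begin{enumerate}
\item a homomorphism $\phi\colon G\to\Aut(\DD)$ and a nonconstant $\phi$--equivariant holomorphic map $F\colon\widetilde X\to\DD$;
\item fully supported Radon measures $(\mu_z)_{z\in\DD}$ on $\R$, such that $g_*\mu_z=\mu_{\phi(g)z}$ and such that $z\mapsto\mu_z(I)$ is harmonic for each bounded interval $I$.
\end{enumerate}
\end{thm}

Section \ref{s:reduce} reduces Theorem \ref{t:main} to Theorem \ref{t:kernel}, and Section \ref{s:dyn} collects the dynamics. Theorem \ref{t:disk} occupies Sections \ref{s:harm}--\ref{s:pluri}. We assemble the proof in Section \ref{s:proof}.

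\subsection{Notes and references}

\subsubsection{Compact manifolds}
Kim--Koberda \cite{KK} showed that $(F_2\times\Z)*\Z$ already obstructs faithful $C^{\bv}$ actions on compact one--manifolds. Kim--Koberda--Rivas \cite{KKR1,KKR2} used $(F_2\times F_2)*\Z$ to lower the regularity. Their result is the closest predecessor of ours, and we will need it.

\begin{thm}[\cite{KKR2}]\label{t:kkr}
If $c(S)\ge3$ and $\tau>0$, then $\Mod(S)$ does not virtually embed into $\Diff_+^{1+\tau}(S^1)$.
\end{thm}

In these works the kernel depends on the action. That is not enough for the line, where one can place infinitely many actions on compact intervals side by side. For $C^1$ actions of the full mapping class group on the circle, see \cite{Pa,MW}.

\subsubsection{Harmonic measures and K\"ahler geometry}
Our harmonic coordinates are a continuous version of those of Deroin--Kleptsyn--Navas--Parwani \cite{DKNP}, which Deroin--Hurtado \cite{DH} applied to lattices. The study of flat circle bundles by harmonic measures is due to Frankel and Thurston; see \cite{AMN}. As far as we recall, pluriharmonicity of such measures over compact K\"ahler manifolds was considered in unpublished work of Frankel and of Deroin--Guirardel. We have not consulted that work, and we claim no novelty for the compact case. The difficulty here is that meridians act nontrivially. The overall route, from harmonic to pluriharmonic to a map onto a Riemann surface, is that of Siu, Sampson and Gromov--Schoen \cite{GS}. Compare Py's use of it for Coxeter groups \cite{Py}.

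\subsubsection{Small surfaces}
We do not settle the case $M=\R$ for $c(S)\in\{2,3,4\}$. There, Theorem \ref{t:kernel} shows only that a faithful $C^{\bv}$ action has no global fixed point.

\begin{que}
Does $B_4$ virtually embed into $\Diff_+^{\bv}(\R)$?
\end{que}

\section{Punctured spheres and finite index subgroups}\label{s:reduce}

Call a subgroup of $\Mod(S)$ \emph{large} if, after capping the boundary of $S$ with marked disks, its image contains two independent pseudo-Anosov elements. By \cite{Iv}, a normal subgroup of a large group is large as soon as its capped image is infinite. High powers of independent pseudo-Anosov elements generate a free group. Taking its commutator subgroup, we obtain:

\begin{lem}\label{l:normal}
Finitely many large normal subgroups of a large group have a large intersection. Every nontrivial normal subgroup of a large subgroup of $\Gamma_n$ is large.
\end{lem}

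The second assertion holds because $\Gamma_n$ is torsion--free.

\begin{lem}\label{l:copies}
The group $\Mod(S)$ contains a copy of $\Gamma_5$ if $c(S)\ge2$, two commuting copies of $\Gamma_5$ if $c(S)\ge5$, and two commuting copies of $\Gamma_7$ if $\chi(S)\le-10$.
\end{lem}

\begin{proof}
A hole will mean a boundary circle or a marked point. The pure mapping class group of a sphere with $n$ holes is the product of $\Gamma_n$ with a free abelian group. That of a torus with two boundary circles contains $B_4$, and hence $\Gamma_5$. Capping a boundary circle with a marked disk, or including an essential subsurface, has central kernel on pure groups. Since $\Gamma_n$ is centerless, these copies survive.

If $c(S)\ge2$, then $S$ contains a five--holed sphere or a two--holed torus. If $c(S)\ge5$, it contains two disjoint subsurfaces of these kinds; the minimal cases are $(g,n+b)=(0,8),(1,5),(2,2),(3,0)$. If $\chi(S)\le-10$, cutting along $g$ curves gives a sphere with at least twelve holes, and this contains two disjoint seven--holed spheres.
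\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} and Corollary \ref{c:half}, given Theorem \ref{t:kernel}]
Let a finite index subgroup $G<\Mod(S)$ act on $M$. We may assume it preserves each component. By Lemma \ref{l:normal}, it suffices to show that the kernel on each component is large. For this it is enough that the kernel meets a copy of $\Gamma_n$ nontrivially, for then it contains a nonabelian free group.

On a circle we apply Theorem \ref{t:bkk} or \ref{t:kkr} to such a copy. On an interval with an endpoint we apply Theorem \ref{t:kernel}. This proves Corollary \ref{c:half}, as the actions for $c(S)\le1$ are obtained from Theorem \ref{t:bkk} by restriction.

On the line, let $H_1,H_2$ be the intersections of $G$ with two commuting copies of $\Gamma_n$. If either has a global fixed point, Theorem \ref{t:kernel} applies. Otherwise one of them contains an element $v$ without fixed points. This is clear if $H_2$ has a discrete orbit. If it has none, then it has a unique minimal set (see Section \ref{s:dyn}), which is fixed pointwise by each element of $H_1$ that has a fixed point. So some element of $H_1$ has no fixed point.

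Say $v\in H_1$. By Theorem \ref{t:bkk} or \ref{t:kkr}, the action of $H_2$ on the circle $\R/\langle v\rangle$ has a nontrivial kernel. This kernel is nonabelian by Lemma \ref{l:normal}, and it acts on $\R$ by powers of $v$. Its commutator subgroup therefore acts trivially on $\R$.
\end{proof}

\section{Background from one--dimensional dynamics}\label{s:dyn}

We use three standard facts about a group $H$ of increasing homeomorphisms of an open interval; see \cite[\S2.2.5]{Na2} and \cite[\S3.5]{DNR}.

\begin{enumerate}
\item[(D1)] Suppose $H$ is finitely generated and has no global fixed point. Then the interior of some compact interval meets every orbit. If no orbit is discrete, then every nonempty closed invariant set contains one and the same minimal set. Collapsing the gaps of this set gives a minimal action on $\R$.
\item[(D2)] An invariant Radon measure defines a translation homomorphism $H\to\R$. Its kernel fixes the support of the measure pointwise, and the other elements have no fixed points.
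\item[(D3)] Say $H$ has a \emph{crossing} if two of its elements send some nondegenerate compact interval to disjoint subintervals of itself. Suppose there is no crossing. Then a component of the open support of an element is either preserved or moved off itself by any other element. Moreover, a finitely generated subgroup preserving an open subinterval preserves a Radon measure on it.
\end{enumerate}

Set $k=0$ in regularity $r=\bv$. In regularity $r=1+\tau$, fix $k$ with $\tau(1+\tau)^k\ge1$. We write $K^{(k)}$ for the $k$th derived subgroup of $K$. The following is Kopell's Lemma \cite{Ko} when $r=\bv$. The H\"older case follows ideas of Navas \cite{Na1} and Kim--Koberda--Rivas \cite{KKR1}.

\begin{lem}\label{l:kopell}
Let $I$ be an interval, and let $v\in\Diff_+^r(I)$ centralize $K<\Diff_+^r(I)$.
\begin{enumerate}
\item Suppose $K$ preserves a compact interval $J$, and that the intervals $v^jJ$, $j\ge0$, have disjoint interiors and lie in a compact subset of $I$. Then $K^{(k)}$ is trivial on $J$.
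\item Suppose $K$ is finitely generated, and that $K$ and $v$ preserve an open interval $U$ having an endpoint in $I$. If $v$ fixes no point of $U$, then $K^{(k+1)}$ is trivial on $U$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Each element of $K$ preserves the shrinking intervals $v^jJ$, so its derivative on them tends uniformly to $1$. A crossing in $J$ would be repeated in every $v^jJ$, so there is none.

Suppose $g_0\in K^{(k)}$ has a support component $J_0\subseteq J$. If $k\ge1$, then $g_0$ lies in the commutator subgroup of a finitely generated subgroup of $K^{(k-1)}$. By (D2) and (D3), this subgroup cannot preserve $J_0$. So some $g_1\in K^{(k-1)}$ moves $J_0$ off itself, inside a support component $J_1$ of $g_1$. Continuing, we obtain elements $g_i\in K$ and intervals $J_0\subset\dots\subset J_k\subseteq J$ with
\[|v^jJ_{i-1}|\le\sup_{x\in v^jJ_i}|g_ix-x|\le C|v^jJ_i|^{1+\tau}.\]
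Thus $\sum_j|v^jJ_0|^\tau<\infty$ in the H\"older case. In either regularity, it follows that the oscillation of $\log(v^j)'$ on $J_0$ is bounded independently of $j$. For $x\in J_0$ we have
\[(g_0^m)'(x)=(g_0^m)'(v^jx)\,\frac{(v^j)'(x)}{(v^j)'(g_0^mx)}.\]
Letting $j\to\infty$ gives a positive lower bound for $(g_0^m)'$ on $J_0$, independent of $m$. This is impossible, since the iterates of a fundamental domain of $g_0$ are disjoint.

(2) We may assume $v$ pushes $U$ toward an endpoint $x_0\in I$. Two elements of $K$ forming a crossing in $U$ would form crossings, and have fixed points, arbitrarily near $x_0$. The fixed points force their derivatives at $x_0$ to equal $1$, which rules out those crossings. By (D3) and (D2), $[K,K]$ fixes some $x\in U$. Now apply (1) to $[K,K]$ and the intervals $v^j[vx,x]$, $j\in\Z$.
\end{proof}

\section{Harmonic coordinates}\label{s:harm}

Through the end of Section \ref{s:pluri}, we keep the hypotheses of Theorem \ref{t:disk}. We put $d^c=i(\bar\partial-\partial)$. The symbol $\lesssim$ denotes inequality up to a constant depending only on $X$, the given action and the number of derivatives taken.

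\subsection{The metric}
Let $s_a$ be a section defining the component $D_a$ of $D$, and choose a smooth Hermitian norm with $y_a=-\log\|s_a\|\ge2$. For a sufficiently large K\"ahler form $\omega_0$ on $\overline X_0$, we equip $X$ with the Carlson--Griffiths metric \cite{CG}
\[\omega=\omega_0+\sum_a\omega_a,\qquad\omega_a=-dd^c\log y_a.\]
Fix a large number $y_0$, and set
\[y=\sum_ay_a,\qquad r_a=1+y-y_a,\qquad N_a=\{y_a\ge y_0\},\qquad X_R=\{y\le R\}.\]

Cover $D_a$ by finitely many small coordinate bidisks in which $D_a$ is the zero set of the first coordinate. Write that coordinate as $e^{i\zeta}$, scaled so that the chart includes all $\im\zeta\ge0$. Write the second coordinate as $e^{iw}$ if its zero set is another component $D_b$, and as $w$ otherwise. Then $(\zeta,w)$ are coordinates on each lift of the chart to $\widetilde X$. The \emph{tangential} vector field $\xi$ is $(\im w)\partial_w$ in the first case and $\partial_w$ in the second.

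Since $y_a-\im\zeta$ is smooth on the bidisk, direct computation gives the following.
\begin{enumerate}
\item[(G1)] On $N_a$, the form $\omega_a$ is the hyperbolic area form in $\zeta$, and $\omega-\omega_a$ is an area form in $w$ alone, for which $|\xi|$ is comparable to $1$. Both statements hold up to errors which are $O(1/y_a)$ with all covariant derivatives.
\item[(G2)] The metric is complete and has finite volume. Near $D_a\cap D_b$ the volume is comparable to $(y_ay_b)^{-2}dy_a\,dy_b$. A unit ball of $\widetilde X$ projects to $X$ with multiplicity $\lesssim\prod_ay_a$.
\item[(G3)] For large $R$, the compact manifold $X_R$ is a deformation retract of $X$. The manifold $\widetilde X$, and the manifolds with boundary $\widetilde X_R$, have uniformly bounded geometry.
\end{enumerate}
Applying (G1) along both branches at a crossing point, we find that on $N_a$
\begin{equation}\label{e:barrier}
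\begin{gathered}
\Delta\log y_a\le-\tfrac12,\qquad\Delta y_a^{3/4}\le0,\qquad\Delta\sqrt{r_a}\le C-\tfrac18\sqrt{r_a},\\
\langle\nabla y,\nabla y_a\rangle\ge\tfrac12y_a^2,\qquad\langle\nabla y,\nabla r_a\rangle\ge\tfrac12r_a^2-C.
\end{gathered}
\end{equation}

\subsection{Coordinates and their energy}
Let $Z$ be $X$ or $X_R$, and fix a base point $o\in\widetilde Z$. On $\widetilde X_R$, harmonic functions are required to satisfy the Neumann boundary condition.

\begin{defn}
A \emph{harmonic coordinate} on $Z$ consists of an action of $G$ on $\R$ by increasing homeomorphisms and a function $h\colon\widetilde Z\times\R\to\R$, such that each $h(\cdot,x)$ is harmonic, each $h(p,\cdot)$ is an increasing homeomorphism of $\R$, and
\[h(gp,gx)=h(p,x),\qquad h(o,x)=x.\]
\end{defn}

This action may differ from the given one. It is recovered from $g^{-1}x=h(go,x)$. The operators $d$, $d^c$ and $\nabla$ always act in the variable $p$.

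For $t\in\R$, let $A_t(p)$ be the value of $dh$ at the point $(p,x)$ with $h(p,x)=t$. This is a one--form on $Z$. Its \emph{energy} is $E(t)=\int_Z|A_t|^2$.

The increments of $h$ in $x$ are positive harmonic functions. By Harnack's inequality, $h(p,\cdot)$ is bi--Lipschitz, and for almost every $x$ the derivative $\rho=\partial_xh$ is a positive harmonic function of $p$. By (G3),
\begin{equation}\label{e:harnack}
|A_t-A_{t'}|\lesssim|t-t'|,\qquad|\nabla^j\rho|\lesssim\rho .
\end{equation}
If $\alpha_x$ is a family of forms or functions on $\widetilde Z$ and $\alpha_x\,dx$ is $G$--invariant, then $\int\alpha_x\,dx$ descends to $Z$. We denote its integral over $Z$ by $\iint\alpha$. For example, $\iint\psi(h)\rho|\nabla h|^2=\int\psi(t)E(t)\,dt$.

\begin{lem}\label{l:exist}
For large $R$ there is a harmonic coordinate on $X_R$ with $E\equiv1$. Moreover, there is a nondecreasing equivariant map $\iota_R\colon\R\to\R$ from the given action to the new one, with $\iota_R(0)=0$.
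\end{lem}

\begin{proof}
Take a smooth compactly supported function $\theta\ge0$ on $\widetilde X_R$ with $\sum_g\theta(gp)=1$. Using the given action, put $H(p,x)=\sum_g\theta(gp)\,gx$. This function is invariant, and is an increasing homeomorphism in $x$.

For $j\ge1$ let $V_\pm=\min\{1,\max\{0,\pm H-j\}\}$. The Neumann resolvent $(1-\Delta)^{-1}$ has a strictly positive kernel of mass one. Starting from $f=0$, iterate
\[f\longmapsto(1-\Delta)^{-1}\big((1-V_+-V_-)f+V_+\big).\]
The iterates are invariant, take values in $[0,1]$, are nondecreasing in $x$, and increase to a fixed point $f_j$. It is harmonic where $|H|<j$, and it tends to $0$ and $1$ as $x\to-\infty$ and $x\to+\infty$. Each increment of $f_j$ in $x$ is either positive everywhere or identically zero.

Choose $[x_0,x_1]$ as in (D1). If $f_j(o,x_0)=f_j(o,x_1)$, then $f_j(o,\cdot)$ is constant on every translate of $[x_0,x_1]$, and hence constant. So we may define
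\[k_j=\frac{f_j-f_j(o,x_0)}{f_j(o,x_1)-f_j(o,x_0)}.\]
Every compact interval is covered by finitely many translates of $[x_0,x_1]$. Hence Harnack's inequality bounds the increments of $k_j$ on compact sets, uniformly for large $j$.

The functions $k_j$ themselves are locally bounded too. Let $m_j(p)$ be the value of $k_j(p,\cdot)$ at the zero of $H(p,\cdot)$. It is invariant, and $|k_j(\cdot,x_0)-m_j|\le C$ on a large ball around a fundamental domain. On this ball, $\sup m_j+C-k_j(\cdot,x_0)$ is nonnegative and harmonic, and it is at most $2C+1$ somewhere in the fundamental domain. Harnack's inequality and $k_j(o,x_0)=0$ now bound $m_j$, and the claim follows.

Let $k_\infty$ be the limit of $k_j$ along a nonprincipal ultrafilter. The functions $k_\infty(\cdot,x)$ form a $G$--invariant ordered family of harmonic functions. Two members are equal or differ everywhere. There is no largest or smallest member, as $k_\infty$ is nonconstant in $x$ and $G$ fixes no point. Add the monotone limits which lie between two members, and fill each remaining gap by convex combinations of its ends. Parametrizing the resulting family by its value at $o$ gives an action on an open interval $I$ and a function $h$ on $\widetilde X_R\times I$. Put $\iota_R=k_\infty(o,\cdot)$.

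If $I$ has a finite endpoint $c$, then the corresponding limit of the family is invariant and harmonic, so it is the constant $c$. Hence each $h(p,\cdot)$ has range $I$, and $|A_t|\lesssim|t-c|$ for any such $c$. For $\psi\in C_c^\infty(I)$,
\begin{align*}
0=\iint\operatorname{div}\big(\psi(h)\rho\nabla h\big)
&=\iint\Big(\psi'(h)\rho|\nabla h|^2+\tfrac12\psi(h)\,\partial_x|\nabla h|^2\Big)\\
&=\tfrac12\int\psi'(t)E(t)\,dt.
\end{align*}
So $E$ is constant. It is not zero, since otherwise the nonconstant monotone function $\iota_R$ would be $G$--invariant. Therefore $I=\R$. An affine change of $h$ completes the proof.
\end{proof}

\begin{lem}\label{l:crude}
The coordinates of Lemma \ref{l:exist} satisfy $|\nabla^jh|\lesssim(\prod_ay_a)^{1/2}$ for $j\ge1$. In particular, the displacement $\sup_x|gx-x|$ of each $g\in G$ is bounded independently of $R$.
\end{lem}

\begin{proof}
Let $B\subset\widetilde X_R$ be a coordinate ball or half--ball of small fixed radius $\delta$. Let $t$ be the mean of $h(\cdot,x)$ on $B$, and put $f=h(\cdot,x)-t$. By \eqref{e:harnack} we have $|\nabla f|\le|A_t|+C|f|$. The Poincar\'e inequality gives
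\[\|\nabla f\|_{L^2(B)}\le\|A_t\|_{L^2(B)}+C\delta\|\nabla f\|_{L^2(B)}.\]
We absorb the last term, and conclude by $E=1$, (G2) and elliptic estimates.
\end{proof}

\section{The Cusp Lemma}\label{s:cusp}

We now let $R\to\infty$. Set
\[\Lambda_a=\sqrt{r_a}+\log y_a,\qquad\Lambda=\min_a\Lambda_a .\]
The function $\Lambda$ is comparable to $\Lambda_a$ for the index $a$ with largest $y_a$. By (G2), $\Lambda^3$ is integrable on $X$.

\begin{lem}[Cusp Lemma]\label{l:cusp}
There is a harmonic coordinate $h$ on $X$ with $E\le1$, together with a nonconstant nondecreasing equivariant map $\iota$ from the given action to the new one. On compact subsets of $X$ the derivatives of $h$ are bounded uniformly in $x$, and on $N_a$ we have
\begin{gather}
|\nabla h|+|\nabla^2h|\lesssim\sqrt y,\qquad|\xi h|+|\nabla(\xi h)|+|dd^ch|\lesssim\Lambda_a,\label{e:cusp1}\\
|A_t|\lesssim|t|+\Lambda_a.\label{e:cusp2}
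\end{gather}
\end{lem}

\begin{proof}
In the first three steps, $h$ denotes the coordinate on $X_R$. Fix $x$ and a component of the preimage of $N_a$ in $\widetilde X$. Its stabilizer has a central meridian, which translates $\re\zeta$. Put $\kappa=0$ if this meridian fixes $x$, and $\kappa=1$ otherwise.

\emph{Step 1: a local model.}
Work in a lift of the $i$th chart. Along $\im\zeta=1$, Lemma \ref{l:crude} gives $|\nabla^jh|\lesssim\sqrt{r_a}$. For real $s$, we also have there
\begin{equation}\label{e:growth}
|h(\zeta+s,w)-h(\zeta,w)|\lesssim\sqrt{r_a}+\sqrt{|s|}+|s|/\sqrt R .
\end{equation}
To see this, integrate the bound of Lemma \ref{l:crude} along the following path: move $w$ until $r_a$ is bounded, raise $\im\zeta$ to $\min\{1+|s|,R/2\}$, translate by $s$, and return.

For each $w$, place the function $s\mapsto h(s+\sqrt{-1},w)$ on both edges of the strip $1\le\im\zeta\le3R$. Let $h_i(\cdot,w)$ be its Poisson extension to the strip. Over $N_a\cap X_R$ this is a convolution in $s$ with a positive kernel of mass one, which is
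\[\lesssim\frac{y_a}{y_a^2+s^2}\,e^{-|s|/2R}.\]
The kernel is harmonic in $\zeta$, so its hyperbolic derivatives obey the same bound. Since convolution commutes with $\xi$, we get from \eqref{e:growth}
\begin{equation}\label{e:model}
|\nabla^{j+1}h_i|\lesssim\sqrt y,\qquad|\nabla^j(\xi h_i)|+|dd^ch_i|+|\nabla^j\Delta h_i|\lesssim\sqrt{r_a}\qquad(j\ge0).
\end{equation}
The last two bounds use $\partial_\zeta\partial_{\bar\zeta}h_i=0$ and (G1). If $\kappa=0$, then the boundary values are periodic, and $|\partial_\zeta h_i|\lesssim\sqrt{r_a}\,e^{-cy_a}$ for some $c>0$.

Where two charts overlap, we have $|h_i-h_{i'}|\lesssim\sqrt{r_a}$. Indeed, the two convolutions sample $h$ along lines which stay at bounded distance in a region of bounded $y_a$, and they are evaluated at heights $\im\zeta$ that differ by $O(1)$. Patch the $h_i$ by a partition of unity which is smooth on $\overline X_0$, and call the result $\hat h$. The gradients of this partition are tangential up to $O(1/y_a)$. Hence
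\[|\hat h-h_i|+|\Delta\hat h|\lesssim\sqrt{r_a}.\]
On the inner boundary $\{y_a=y_0\}$ we have $|h-\hat h|\lesssim\sqrt{r_a}$. On the outer boundary $\{y=R\}$ we have
\[|\langle\nabla y,\nabla\hat h\rangle|\lesssim r_a^{3/2}+\kappa R^{3/2},\]
because $|\nabla y|\lesssim R$ and the tangential part of $\nabla y$ is $O(r_a)$.

\emph{Step 2: comparison.}
Put
\[V=C_1\big(\sqrt{r_a}+C_2\log y_a+\kappa R^{-1/4}y_a^{3/4}\big).\]
For large $C_2$, the inequalities \eqref{e:barrier} give $\Delta V\le-\frac18C_1\sqrt{r_a}$. They also give $\langle\nabla y,\nabla V\rangle\ge cC_1(r_a^{3/2}+\kappa R^{3/2})$ on the outer boundary, where one of $y_a,r_a$ is at least $R/2$.

So we may choose $C_1$, independently of $R$ and $x$, such that $f=\pm(h-\hat h)-V$ has the following properties: $\Delta f\ge1$ in the interior, $f\le0$ on the inner boundary, and $\langle\nabla y,\nabla f\rangle\le-1$ on the outer boundary. For fixed $R$, the function $f$ and its derivatives are bounded, and its domain is cocompact. Translating a maximizing sequence by deck transformations and passing to a limit, we may assume that the supremum of $f$ is attained. This can only happen on the inner boundary. Therefore
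\begin{equation}\label{e:compare}
|h-h_i|\lesssim\Lambda_a+\kappa R^{-1/4}y_a^{3/4}.
\end{equation}

\emph{Step 3: the level zero.}
Finitely many lifted charts, restricted to bounded ranges of $\re\zeta$ and $\re w$, project onto $N_a$. For each of them, pick a fixed point of its meridian in the given action, and let $x_i$ be its image under $\iota_R$. The map $\iota_R$ is monotone and equivariant, so Lemma \ref{l:crude} bounds it on compact sets independently of $R$. Thus $|x_i|\lesssim1$.

Integrating Lemma \ref{l:crude} and using periodicity, we get $|h_i(\cdot,x_i)|\lesssim\sqrt{r_a}$ within a fixed distance of the restricted chart. By \eqref{e:compare} with $\kappa=0$ and the gradient estimate,
\begin{equation}\label{e:fixed}
|h(\cdot,x_i)|+|\nabla h(\cdot,x_i)|\lesssim\Lambda_a
\end{equation}
on the restricted chart. Now \eqref{e:harnack} yields \eqref{e:cusp2} on all of $N_a\cap X_R$.

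\emph{Step 4: the limit.}
By Lemma \ref{l:crude} and Harnack's inequality, a sequence of these coordinates with $R\to\infty$ converges locally uniformly to a harmonic coordinate $h$ on $X$. The convergence is smooth in $p$, and $E\le1$. Along an ultrafilter, $\iota_R$ converges to a nondecreasing equivariant map $\iota$. The estimate \eqref{e:cusp2} passes to the limit. We get \eqref{e:cusp1} from \eqref{e:model}, \eqref{e:compare} and interior Schauder estimates for $h-h_i$, since the term involving $R$ tends to zero.

As $\Lambda^2$ is integrable, dominated convergence gives $E(0)=1$. Suppose $\iota$ were constant, and thus zero. Then $h(\cdot,0)$ descends to a harmonic function on $X$, which is square integrable by \eqref{e:fixed}. It is constant because $X$ is complete \cite{Ya}. Then $A_0=0$, contradicting $E(0)=1$.
\end{proof}

\section{Pluriharmonicity and maps to the disk}\label{s:pluri}

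Let $h$ be given by the Cusp Lemma. Fix a smooth compactly supported function $\psi_0$ which equals $1$ on $[-1,1]$. For $L\ge1$ put $\psi(t)=\psi_0(t/L)^2$. Inside integrals over $X$, the functions $\psi,\psi',\psi''$ are evaluated at $h$. Since $X$ is complete, Stokes' theorem holds for an integrable form with integrable differential.

\begin{lem}\label{l:pluri}
Each function $h(\cdot,x)$ is pluriharmonic.
\end{lem}

\begin{proof}
Put $P=dd^ch$, $\gamma=dh\wedge d^ch$ and $q=|\nabla h|^2$. The form $P$ is primitive, so $P\wedge P$ is a negative constant times $|P|^2\omega^2$. For every real $(1,1)$--form $\Omega$,
\begin{equation}\label{e:sym}
d\rho\wedge d^ch\wedge\Omega=\tfrac12\,\partial_x\gamma\wedge\Omega .
\end{equation}
We have $d\gamma=-dh\wedge P$, $d^c\gamma=-d^ch\wedge P$ and $dd^c\gamma=-P\wedge P$. It follows that
\[dd^c(\rho\gamma)=\gamma\wedge\partial_xP-\partial_x\gamma\wedge P-\rho P\wedge P,\]
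and hence that
\[dd^c(\rho\gamma)+4\,d(\rho\,d^ch\wedge P)=3\rho P\wedge P+\partial_x(\gamma\wedge P).\]
We multiply by $\psi$ and integrate by parts, using $\gamma\wedge\gamma=0$. This gives
\begin{equation}\label{e:bochner}
3\iint\psi\rho\,P\wedge P=-2\iint\psi'\rho\,\gamma\wedge P .
\end{equation}
To justify this, insert the cutoff $\psi_0(y/R)$, whose derivatives are bounded. On the support of $\psi$, every term is $O_L(\Lambda^3)$ by the Cusp Lemma, so we may let $R\to\infty$.

It remains to show that the right side of \eqref{e:bochner} is small. Let $\chi_0\colon\R\to[0,1]$ be smooth, zero below $1$ and one above $2$. For large $T$, set
\[\vartheta_a=\chi_0(y_a/T)\,\chi_0(y_a/r_a^2).\]
These functions have disjoint supports. Let $W$ be the set where $y_a\le2r_a^2$ for every $a$. From (G2) one checks that
\[\int_Wy\Lambda<\infty,\qquad\int_{\{y_a\ge r_a^2\}}\sqrt y\,\Lambda^3<\infty .\]
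Let $\epsilon(T)$ be the total contribution of $\{y\ge T\}$ to these integrals, so that $\epsilon(T)\to0$.

Outside a compact set depending on $T$, the function $1-\sum\vartheta_a$ is supported in $W\cap\{y\ge T\}$. There $|\gamma\wedge P|\lesssim y\Lambda$. Since $\int|\psi'|\,dt\lesssim1$, this region contributes $O(\epsilon(T))$ to the right side of \eqref{e:bochner}.

On the support of $\vartheta_a$, (G1) and \eqref{e:cusp1} give $\gamma=q\,\omega_a+O(\sqrt y\,\Lambda)$. As $|P|\lesssim\Lambda$, we may replace $\gamma$ by $q\,\omega_a$ at a cost of $O(\epsilon(T))$. We apply Stokes' theorem to $\vartheta_aq\psi'\rho\,d^ch\wedge\omega_a$, use \eqref{e:sym}, and integrate by parts in $x$:
\begin{align*}
\iint\vartheta_a\psi'\rho\,q\,P\wedge\omega_a
=&-\iint\psi'\rho\;d(\vartheta_aq)\wedge d^ch\wedge\omega_a\\
&+\frac12\iint\vartheta_a\big(\psi'\,\partial_xq-\psi''\rho\,q\big)\,\gamma\wedge\omega_a .
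\end{align*}
Wedging with $\omega_a$ retains essentially only tangential derivatives. More precisely, real one--forms satisfy
\[|\alpha\wedge\beta\wedge\omega_a|\lesssim|\alpha(\xi)|\,|\beta(\xi)|+|\alpha||\beta|/y_a .\]

By \eqref{e:cusp1} we have $|\xi q|\lesssim\sqrt y\,\Lambda$ and $|d(\vartheta_aq)|\lesssim y$. Also, $|\xi\vartheta_a|$ is bounded on $W$ and is $O(1/y)$ off $W$. So the first integral on the right is $O(\epsilon(T))$.

In the second integral we have $|\gamma\wedge\omega_a|\lesssim\Lambda^2$. We also have $|\partial_xq|\lesssim\rho\sqrt y$ by \eqref{e:harnack}, and $q\lesssim\sqrt y\,(L+\Lambda)$ by \eqref{e:cusp1} and \eqref{e:cusp2}. Since $\int|\psi''|\,dt\lesssim1/L$, this integral is $O(\epsilon(T))$ as well. None of these bounds depends on $L$.

On the remaining compact set $\gamma$ is bounded, and we use Cauchy--Schwarz with $|\psi'|\lesssim\sqrt\psi/L$. Thus $I_L=\iint\psi\rho|P|^2$ satisfies
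\[I_L\le C_T\sqrt{I_L/L}+C\epsilon(T).\]
Letting first $L$ and then $T$ tend to infinity gives $P=0$.
\end{proof}

Write $u_{xs}=h(\cdot,s)-h(\cdot,x)$ and $\rho_x=\rho(\cdot,x)$.

\begin{lem}\label{l:rank}
Any two of the holomorphic forms $\partial u_{xs}$ have zero wedge product.
\end{lem}

\begin{proof}
For almost every $x$, the form $\Theta=\rho_x^{-1}d\rho_x\wedge d^c\rho_x$ is closed and semipositive, and $|\Theta|\lesssim\rho_x$. Abbreviate $u=u_{xs}$, and put
\begin{gather*}
\beta=\int_x^\infty e^{-u}\,d^c\rho_s\,ds=\int_x^\infty e^{-u}\rho_s\,d^cu\,ds,\\
Q=\int_x^\infty e^{-u}\rho_s\,\Theta\wedge du\wedge d^cu\,ds\ \ge0 .
\end{gather*}
Here $e^{-u}\rho_s\,ds$ is a probability measure. Since $|du|\lesssim u$, we have $|\beta|\lesssim1$ and $|Q|\lesssim\rho_x$. Using $dd^c\rho_s=0$ and arguing as in \eqref{e:sym}, we get
\[\Theta\wedge d\beta=-\frac12\int_x^\infty e^{-u}\,\partial_s(\Theta\wedge du\wedge d^cu)\,ds=-\frac12Q .\]
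Stokes' theorem, followed by Cauchy--Schwarz for the semipositive form $\Theta$, gives
\begin{align*}
\frac12\iint\psi Q&=\iint\psi'\,dh\wedge\Theta\wedge\beta\\
&\lesssim\Big(\iint\psi Q\Big)^{1/2}\Big(L^{-2}\int\psi_0'(t/L)^2E(t)\,dt\Big)^{1/2}.
\end{align*}
Hence $\iint\psi Q\lesssim1/L$, and so $Q=0$. This says that $\partial\rho_x\wedge\partial u_{xs}=0$ for almost every $x$ and all $s>x$. Subtracting two such identities and integrating in $x$ proves the lemma for intervals with disjoint interiors. The general case follows by subdivision.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disk}]
If every $u_{xs}$ were constant, the new action would be by translations. The given action would then preserve the Stieltjes measure of $\iota$. So some $u_{xs}>0$ is the real part of a nonconstant holomorphic function $\Phi$ on $\widetilde X$. Let $\mathcal R$ be the ring of holomorphic functions $f$ with $df\wedge d\Phi=0$, and let $\mathcal K$ be its field of fractions. By Lemma \ref{l:rank}, the ring $\mathcal R$ is $G$--invariant, and every $u_{xs}$ is the real part of one of its elements.

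We factor $\mathcal R$ through a Riemann surface, following a classical construction; see \cite{St}. The kernel of $d\Phi$ extends to a nonsingular holomorphic foliation on the complement $X'\subset\widetilde X$ of an invariant discrete set. For $p\in X'$, let $\mathcal O_p\subset\mathcal K$ be the subring of elements holomorphic at $p$. Let $\Sigma$ be the set of these subrings.

On a foliated box about $p$, every element of $\mathcal K$ is a meromorphic function of a transverse coordinate $\sigma$. Choose $f_0\in\mathcal K$ of least positive order $m$ at $p$, and change $\sigma$ so that $f_0=\sigma^m$. All orders are multiples of $m$. Subtracting leading terms shows that every element of $\mathcal K$ is a meromorphic function of $f_0$ on the box. So for $p'$ in the box, $\mathcal O_{p'}$ and $f_0(p')$ determine each other. The functions $f_0$ thus give compatible charts on $\Sigma$. It is Hausdorff since $\mathcal K$ separates its points, and it is connected since $X'$ is.

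The group $G$ acts holomorphically on $\Sigma$. As $\re\Phi>0$, the universal cover of $\Sigma$ is $\DD$. Since $X'$ is simply connected, the map $X'\to\Sigma$ lifts to a nonconstant map $F\colon X'\to\DD$, equivariant for a homomorphism $\phi\colon G\to\Aut(\DD)$. It extends to $\widetilde X$ by Hartogs' theorem.

We can now write $u_{xs}=\hat u_{xs}\circ F$, where $\hat u_{xs}$ is harmonic on $\DD$ and positive for $x<s$. Let $\mu_z$ be the Stieltjes measure of $x\mapsto\hat u_{0,\iota(x)}(z)$. These measures are nonzero, equivariant and harmonic in $z$. By Harnack's inequality they have a common support, which is $\R$ by minimality.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

Let $n\in\{5,7\}$, and let $G<\Gamma_n=\pi_1(M_{0,n})$ have finite index. An essential curve $a$ has two sides $Y,Y'$. We write $G(Y)$ for the subgroup of $G$ supported on $Y$; it contains a power of the Dehn twist about $a$. The groups $G(Y)$ and $G(Y')$ are finitely generated and commute. Together they generate a finite index subgroup of the stabilizer of $a$. The group $G(Y)$ is cyclic if $Y$ has two marked points, and is not solvable otherwise. Call $a$ \emph{special} if one side has exactly three marked points.

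\begin{lem}\label{l:surface}
There is a smooth projective surface $\overline X_0\subseteq\overline M_{0,n}$, meeting the boundary transversally in a divisor $D$, such that $\pi_1(\overline X_0\setminus D)=\Gamma_n$ and such that the components of $D$ coming from special curves support a big effective divisor $B$.
\end{lem}

\begin{proof}
For $n=5$, take $\overline M_{0,5}$ and its boundary, which is ample.

For $n=7$, let $B$ be the sum of the boundary divisors indexed by $123$, $1235$, $1236$ and $1237$. Let $L_1,L_2$ be the fiber classes of the maps to $\overline M_{0,4}$ which remember the points $1234$ and $4567$, respectively. These classes are nef. On a general intersection of two such fibers we may write
\[p_4=\infty,\qquad p_i=\alpha x_i+\beta\quad(i\le3),\qquad p_j=\gamma x_j\quad(j\ge5),\]
with the $x_i$ fixed. This surface is the plane of points $[\alpha:\beta:\gamma]$, blown up at the six points where four of the $p_i$ collide. On it, $B$ restricts to the total transform of the line $\alpha=0$. Hence $B^2L_1L_2=1$.

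Perturb the $L_i$ to ample rational classes, and let $\overline X_0$ be the intersection of general members of large multiples. Then $B^2>0$ on $\overline X_0$, so $B$ is big there. The fundamental group is given by the Lefschetz theorem for smooth quasi--projective varieties \cite[Part II, 1.2]{GM}.
\end{proof}

Let $X$ be the cover of $\overline X_0\setminus D$ corresponding to $G$. Its meridians are powers of Dehn twists, and its local fundamental groups inject. The fundamental group of each component of the tube $N_a\subset X$ maps into the stabilizer of the corresponding curve.

\begin{lem}\label{l:detect}
\begin{enumerate}
\item A nonzero homomorphism $G\to\R$ is nonzero on $G(Y)$ for some side $Y$ of a special curve.
\item Let $F$ and $\phi$ be as in Theorem \ref{t:disk}. Then some special curve has sides $Y,Y'$ such that $\phi(G(Y'))$ is trivial, and such that every nonnegative harmonic function on $\DD$ invariant under $\phi(G(Y))$ is constant.
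\end{enumerate}
\end{lem}

\begin{proof}
On a projective surface, a nonzero closed positive $(1,1)$--current which charges no curve has a nonzero nef class. It therefore has positive intersection with every big divisor.

(1) Suppose not. Each curve lies on one side of a special curve, so the homomorphism kills all multitwists in $G$. It thus extends to a smooth compactification of $X$ dominating $\overline X_0$. There it is the real part of the class of a holomorphic one--form $\alpha\ne0$. This form is exact near the preimage of each component of $B$, so it restricts to zero on the curves in that preimage. Then $i\alpha\wedge\bar\alpha$ has zero intersection with the pullback of $B$, a contradiction.

(2) Let $\eta$ be the pullback under $F$ of the hyperbolic area form. By the Schwarz lemma, $dF$ is bounded for the metric of Section \ref{s:harm}. Forms which are bounded for this metric, and have bounded differential, define currents on $\overline X_0$ with no residue along $D$ \cite[\S1]{Mu}. So $\eta$ pushes forward to a current as above. It has positive intersection with some component $D_a$ of $B$.

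An abelian subgroup of $\Aut(\DD)$ preserves a bounded primitive of the area form. So if $\phi$ had virtually abelian image on each component of $N_a$, then by averaging the current would be exact near $D_a$. Hence the image is not virtually abelian on some component. Let $Y,Y'$ be the sides of the corresponding curve. One of $\phi(G(Y))$ and $\phi(G(Y'))$, say the first, is nonabelian. Its centralizer in $\Aut(\DD)$ is trivial, so the second is trivial.

In particular $\phi$ kills a meridian of this tube. Being bounded, $F$ extends holomorphically across $D_a$, away from the crossings, on a cover of the tube finitely branched along $D_a$. Its boundary value is not constant, since otherwise the image of the tube group would fix a point of $\DD$ and be abelian. Compose this boundary value with a function as in the statement. The result descends to a nonnegative harmonic function on a finite cover of $D_a$ minus finitely many points, and so it is constant. The boundary value of $F$ is an open map, so the original function is constant.
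\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kernel}]
Consider an action as in the statement, and a component $U$ of the complement of its global fixed set. Then $U$ has an endpoint in the ambient interval. We will show that the kernel of the action on $U$ contains a member of a finite list of nontrivial normal subgroups, which depends only on $G$ and $r$. By Lemma \ref{l:normal} these subgroups intersect nontrivially, and the theorem follows. In forming the list, we use that there are only finitely many $G$--orbits of curves. Let $k$ be as in Lemma \ref{l:kopell}.

\emph{Case 1: some meridian has no fixed point in $U$.}
It centralizes $G(Y)$, where $Y$ is a side of its curve with at least three marked points. By Lemma \ref{l:kopell}(2), the nontrivial group $G(Y)^{(k+1)}$ acts trivially on $U$.

From now on every meridian has a fixed point in $U$.

\emph{Case 2: $G$ preserves a Radon measure on $U$.}
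By (D2) and Lemma \ref{l:detect}(1), there is a special curve with sides $Y,Y'$ and an element $v\in G(Y)$ without fixed points in $U$. If $n=7$, then $G(Y')^{(k+1)}$ is nontrivial and acts trivially by Lemma \ref{l:kopell}(2). If $n=5$, then $Y$ has three marked points, as $v$ is not a meridian. So $G(Y')$ is generated by a meridian, and it fixes the $v$--orbit of some point of $U$. By Lemma \ref{l:kopell}(1) with $k=0$, it acts trivially.

\emph{Case 3: $G$ preserves no Radon measure on $U$.}
Collapse the gaps of the minimal set, and apply Theorem \ref{t:disk} to the resulting action on $\R$. Take $Y,Y'$ as in Lemma \ref{l:detect}(2). After conjugating, we may assume that their common boundary is one of finitely many fixed representatives.

Let $K=G(Y')$ if this group is cyclic, which happens only when $n=5$. Otherwise let $K=[G(Y'),G(Y')]$. In both cases $K^{(k)}$ is nontrivial. The group $G(Y')$ preserves the fully supported measure $\mu_0$. By (D2), $K$ acts trivially on the collapsed line. So its normal closure $N$ in $G$ fixes the minimal set pointwise and preserves every gap.

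Fix a finite generating set $\mathcal S$ of $G$ containing the identity. We claim that no point $x$ of the collapsed line is fixed by all of the groups $sG(Y)s^{-1}$, for $s\in\mathcal S$. Declare $x'\le x''$ equivalent if $\mu_z([x',x''))$ is independent of $z$. This defines a $G$--invariant equivalence relation. By Lemma \ref{l:detect}(2), any two fixed points of $G(Y)$ are equivalent. If the claim failed, then $s^{-1}x$ would be equivalent to $x$ for each $s\in\mathcal S$. The class of $x$ would be $G$--invariant, and hence dense. Then all the $\mu_z$ would coincide and would be $G$--invariant, which is excluded. This proves the claim.

It follows that each gap $J$ is moved by an element $v$ of some $sG(Y)s^{-1}$. Inverting $v$ if needed, the gaps $v^jJ$ move toward an endpoint of $U$ lying in the ambient interval. By Lemma \ref{l:kopell}(1), the group $sK^{(k)}s^{-1}$ is trivial on $J$. So is its normal closure $N_s$ in $N$. Therefore $\bigcap_{s\in\mathcal S}N_s$ acts trivially on every gap, and hence on $U$. This intersection is nontrivial by Lemma \ref{l:normal}, and it depends only on $G$, $k$ and the representative $Y$. Its normal closure in $G$ is the last type of entry on our list.
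\end{proof}

\end{document}
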